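\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assertion}{Assertion}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}
\title{Thin isotopies of links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two positions of a non-splittable link with trunk at most $t$ are joined by an isotopy with trunk $O(t^3)$, and that two diagrams with tree-width at most $k$ are joined by Reidemeister moves through diagrams with tree-width $O(k)$. The constants do not depend on the link.
\end{abstract}

\section{Introduction}

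Gabai's {\it thin position} \cite{G} places a link so that it meets the level spheres economically. Heath and Kobayashi \cite{HK1,HK2} related thin positions to systems of disjoint 2-spheres, and used these systems to search for them. One also wants to know how to get from a given position to a thin one, or from one thin position to another. Schultens \cite{Sc} introduced the width complex for this purpose, and asked whether a thin position can always be reached without increasing the width. Zupan \cite{Z} showed that it cannot, even for the unknot. This leaves the question of how thick a link may be forced to become on the way. We measure thickness by Ozawa's {\it trunk} \cite{O}, the largest number of points of the link in one level. A bound on the width gives a bound on the trunk, but a bound on the trunk restricts neither the width nor the number of critical points. For instance, every connected sum of trefoils has trunk $4$.

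For diagrams the corresponding measure is path-width, and its branched version is tree-width. The latter has been studied by means of sphere decompositions by de Mesmay, Purcell, Schleimer and Sedgwick \cite{MPSS} and by Lunel and de Mesmay \cite{LM}. Bodlaender, Burton, Fomin and Grigoriev \cite{BBFG} showed how to simplify diagrams of tree-width two. In general, the bounds on Reidemeister moves due to Coward and Lackenby \cite{CL} and to Lackenby \cite{La} control the intermediate diagrams, but only in terms of the number of crossings.

The purpose of this paper is to show that thin positions, and more generally positions of small trunk, are always joined by isotopies of small trunk. There is a universal constant $C$ such that the following hold for every non-splittable link, and in particular for every knot. Two positions with trunk at most $t$ are joined by an isotopy with trunk at most $Ct^3$ (Theorem~\ref{trunk}). Two diagrams with tree-width at most $k$ are joined by Reidemeister moves through diagrams with tree-width at most $Ck$, and the same is true for path-width with the bound $Ck^3$ (Theorem~\ref{main}). To our knowledge, no bound depending only on $t$ or $k$ was known. The bound for tree-width is optimal up to the constant. For the trunk we show in Section~5 that $2t$ can be necessary; we do not know whether a linear bound holds.

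The proof replaces the two diagrams by two systems of 2-spheres, and makes these disjoint by surgery along innermost disks, as in Hatcher's work on sphere systems \cite{Ha}. Such surgeries can in general produce knotted complementary pieces. The main point is a symmetry condition on the pair of systems (Property~1) which prevents this and which survives every surgery. To obtain a pair with this property we use the graphic of Rubinstein and Scharlemann \cite{RS}, in the form given by Kobayashi and Saeki \cite{KS}. For the trunk we also use an idea of Erten and Kobourov \cite{EK} from graph drawing.

\section{Preliminaries}

Throughout, $L$ is a non-splittable link in the oriented 3-sphere. The letter $C$ denotes a universal constant, which may change from one occurrence to the next. Diagrams lie on $S^2$ and are considered up to isotopy. We regard a diagram as a graph whose vertices are the crossings; a circle without crossings is given one vertex. Every diagram of $L$ is connected.

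\head{Layouts}

A {\it layout} of a finite graph $\Gamma$ is a map from its vertices to the nodes of a finite tree $T$. The {\it route} of an edge is the path in $T$ between the images of its ends. The {\it load} of a node is the number of edges whose routes contain it. Let $\tau(\Gamma)$ be the least possible maximum load, and let $\lambda(\Gamma)$ be the same with $T$ required to be a path (compare \cite{HW}). For a diagram $D$ with tree-width $\mathrm{tw}(D)$ we have
$$\mathrm{tw}(D)+1\le 2\tau(D),\qquad \tau(D)\le 4(\mathrm{tw}(D)+1).$$
For the first inequality, take as the bag at a node the ends of the edges counted in its load. For the second, send each vertex to a node whose bag contains it. The same inequalities relate $\lambda$ to path-width.

We write $\omega$ for either $\tau$ or $\lambda$. Two diagrams are {\it $k$-equivalent} if they are joined by Reidemeister moves through diagrams with $\omega\le k$.

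\begin{proposition}\label{pass}
Let $D$ be a diagram of $L$, and let $D'$ be obtained by replacing an arc $\alpha$ with an arc $\alpha'$. Suppose that $\alpha\cup\alpha'$ is a simple closed curve, and that both arcs pass over (or both under) everything that they meet. Let $\Gamma$ be the plane graph $D\cup\alpha'$. Then $D$ and $D'$ are $C\omega(\Gamma)$-equivalent.
\end{proposition}

\begin{proof}
Let $\Delta$ be a disk bounded by $\alpha\cup\alpha'$. Since $\Gamma$ is connected, it gives a cell decomposition of $\Delta$. Collapse the 2-cells along a spanning tree of the dual graph, starting from an edge of $\alpha'$. What remains is a tree, which collapses to $\alpha$. Hence there are elementary expansions $\alpha=K_0\subset K_1\subset\dots\subset K_m=\Delta$.

Move $\alpha$ across $\Delta$, above (or below) the rest of the diagram, so that at the $i$-th stage it follows the frontier of a thin neighborhood of $K_i$. At the last stage it is parallel to $\alpha'$, and we move it onto $\alpha'$. Every diagram that occurs has a bounded number of parallel strands along each edge of $\Gamma$, a bounded number of crossings near each vertex of $\Gamma$, and no other crossings. Given a layout of $\Gamma$, send each crossing to the node of the nearby vertex. The loads grow by a bounded factor.
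\end{proof}

\head{Systems and mirrors}

Let $\Sigma$ be a finite union of disjoint 2-spheres transverse to $L$ and meeting every component of $L$. The points of $\Sigma\cap L$ are {\it punctures}, and the closures of the components of $S^3\setminus\Sigma$ are {\it pieces}. A {\it mirror} for a piece $P$ is a connected planar surface $\Pi$, properly embedded in $P$, which contains $L\cap P$ and meets each component of $\partial P$ in exactly one circle. One side of $\Pi$ is chosen as the positive side. A {\it system} is such a union $\Sigma$ together with a mirror $\Pi_P$ for every piece $P$. Mirrors of adjacent pieces need not match.

Let $H(\Sigma)$ be the graph whose vertices are the punctured spheres of $\Sigma$ and whose edges are the arcs of $L\setminus\Sigma$. Put $\omega(\Sigma)=\omega(H(\Sigma))$. Each sphere has at most $\omega(\Sigma)$ punctures. Deleting spheres does not increase $\omega$, because the route of a concatenation of edges lies in the union of their routes.

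\head{Diagrams obtained from a system}

Let $S$ be a sphere of a system $\Sigma$, with adjacent pieces $P_0$ and $P_1$, and fix an orientation of $S$. Choose a path of orientation preserving diffeomorphisms $\psi_u$ $(0\le u\le1)$ from $S$ to the round sphere such that, for $i=0,1$, the map $\psi_i$ takes $\Pi_{P_i}\cap S$ to the equator $e$ and its positive side to the northern hemisphere. Insert a collar $(S,S\cap L)\times[0,1]$ between $P_0$ and $P_1$. The annulus $\bigcup_u\psi_u^{-1}(e)\times\{u\}$ joins the two mirrors. The points $\psi_u(S\cap L)$ trace a spherical braid. Generically it misses the poles, and projection along meridians gives a braid diagram in the annulus.

Doing this for every $S$, we obtain a 2-sphere made of mirrors and annuli, and a diagram of $L$ on it, which we view from the positive side. We call it a {\it diagram of $\Sigma$}.

\begin{proposition}\label{diagrams}
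Any two diagrams of a system $\Sigma$ are $C\omega(\Sigma)$-equivalent.
\end{proposition}

\begin{proof}
Start from an optimal layout of $H(\Sigma)$. Expand each node into a path, and list along it the crossings in the collars of the spheres at that node, collar by collar and in order of $u$. This proves the following.
\begin{quote}
$(*)$ If the part of a diagram in each collar meets each concentric circle in at most $C\omega(\Sigma)$ points, and the diagram is unchanged outside the collars, then it has $\omega\le C\omega(\Sigma)$.
\end{quote}
In particular this holds for every diagram of $\Sigma$.

By Smale's theorem \cite{Sm}, $SO(3)\to\mathrm{Diff}^+(S^2)$ is a homotopy equivalence. The subgroup preserving the northern hemisphere is connected, and contains the loop of rotations that generates $\pi_1(SO(3))$. Hence the space of paths $\psi$ allowed for a given $S$ is connected. During a generic deformation of $\psi$, the diagram in the collar changes by isotopies, by Reidemeister moves between braid diagrams, and by the passage of a strand through a pole. In the last case an arc $\alpha$ going part of the way around the annulus is replaced by an arc $\alpha'$ going the other way, and both pass over, or both under, the other strands. The argument for $(*)$ also applies when both arcs are drawn. So Proposition~\ref{pass} completes the proof.
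\end{proof}

\begin{remark}\label{moves}
In each of the following cases, the old and the new system have a diagram in common.
\begin{enumerate}
\item A mirror is moved by an isotopy of the pair $(P,L\cap P)$. Indeed, the restriction of the isotopy to $\partial P$ can be added to the paths $\psi$ without changing the braids.
\item A sphere is added in the interior of a piece, meeting the mirror transversely in one circle, and the two parts of the mirror are taken as mirrors. Here we use a constant path $\psi$ on the new sphere.
\end{enumerate}
\end{remark}

The next proposition shows that the choice of mirror is unimportant in a small piece. We use Hilden's theorem \cite{Hi}, with the generators as in \cite{Bi}: the mapping classes of the $2r$-punctured sphere which extend over the ball containing $r$ standard caps form the group generated by
$$\sigma_1,\qquad \sigma_2\sigma_1^2\sigma_2,\qquad \sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}\quad(1\le i<r).$$

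\begin{proposition}\label{change}
Suppose that a piece $P$ of a system $\Sigma$ contains at most $n$ arcs of $L$. If its mirror $\Pi$ is replaced by any other mirror $\Pi'$, then the old and the new diagrams are $C(\omega(\Sigma)+n)$-equivalent.
\end{proposition}

\begin{proof}
Since $L$ is non-splittable, each unpunctured sphere bounds a ball missing $L$, and the contents of this ball do not affect the diagrams. So we may suppose that $P$ meets $L$. We fill in its unpunctured boundary spheres and extend both mirrors by disks. The remaining boundary spheres and the arcs of $L\cap P$ have connected union, because the diagrams are connected.

Suppose that an arc $\gamma$ of $L\cap P$ joins distinct boundary spheres $S_1$ and $S_2$. By Remark~\ref{moves}(1), we may suppose that both mirrors are products near these spheres and that they agree, with their positive sides, near $\gamma$. Let $Q$ be a thin neighborhood of $S_1\cup\gamma\cup S_2$ in $P$. Its frontier $S^*$ meets each mirror in one circle, so we may add $S^*$ to both systems.

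The piece $Q$ consists of a neighborhood of $\gamma$ and two products $E_i\times I$, where $E_i\subset S_i$ is a disk. In $E_i\times I$ the mirrors are $a_i\times I$ and $a_i'\times I$, for arcs $a_i,a_i'$ agreeing near $\partial E_i$. An isotopy from $a_i$ to $a_i'$ relative to $\partial E_i$ determines a braid diagram in a rectangle. For the mirror $\Pi\cap Q$, put these two isotopies at the inner end of the collar of $S^*$. For the mirror $\Pi'\cap Q$, put them instead at the ends of the collars of $S_1$ and $S_2$ adjacent to $Q$. Make all other choices equal. The resulting diagrams differ only by sliding each rectangle along parallel strands, so they are the same. Thus we may change the mirror in $Q$.

The rest of $P$ has one fewer boundary sphere. We repeat the step, always using the last added sphere as $S_1$, until the rest of $P$ is a ball $B$. The added spheres are nested. Placing them in order on a new path, attached at an end of the tree of the layout, shows that all the systems used have $\omega\le\omega(\Sigma)+Cn$.

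It remains to change the mirror in $B$, which contains $r\le n$ arcs. We may suppose that $r>0$. For either mirror, the diagram in $B$ and its collar is an annular braid closed off by $r$ disjoint arcs. Pull nested arcs inward over the arcs around them. This changes it to a braid closed off by $r$ standard caps, through diagrams meeting each concentric circle in at most $2r$ points. Call the two braids so obtained $\beta$ and $\beta'$. They define the same tangle relative to the boundary, so the mapping class of $\beta^{-1}\beta'$ extends over the standard caps. By Hilden's theorem, $\beta'$ is isotopic as a spherical braid to $\beta$ followed by a word in the generators above, and possibly by a full twist. The isotopy is treated as in Proposition~\ref{diagrams}, and the full twist is removed by rotating the caps. The letters of the word are then removed one at a time, starting next to the caps. Each letter involves at most two caps, and is removed by a bounded number of Reidemeister moves. The argument for $(*)$ applies to all these diagrams.
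\end{proof}

\section{Pairs of sphere systems}

Let $\Sigma$ and $\Sigma'$ be systems which meet transversely, in circles disjoint from $L$. The closures of the components of $\Sigma\setminus\Sigma'$ and of $\Sigma'\setminus\Sigma$ are called {\it faces}. The closures of the components of $S^3\setminus(\Sigma\cup\Sigma')$ are called {\it cells}. Each face of one system is a properly embedded planar surface in a piece of the other.

A mirror {\it bisects} such a surface $A$ if it is transverse to $A$, meets each component of $\partial A$ transversely in exactly two points, and each of its two closed sides meets $A$ in a non-empty connected set. In particular the mirror meets a bisected sphere in one circle, a bisected disk in one arc, and a bisected annulus in two spanning arcs. A planar surface obtained by gluing bisected surfaces along boundary circles is bisected.

\medskip
\noindent{\bf Property 1}\quad In every piece of either system, the mirror bisects all the faces of the other system that lie in that piece.

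\subsection{Surgery along disk faces}

Let $E$ be a disk face of $\Sigma'$, possibly punctured. It lies in a piece $P$ of $\Sigma$, and $c=\partial E$ lies on a sphere $S$ of $\Sigma$. {\it Surgery along $E$} replaces $S$ by two spheres, each consisting of a disk of $S\setminus c$ and a parallel copy of $E$. It removes one circle from $\Sigma\cap\Sigma'$. The roles of the two systems may be exchanged.

\begin{assertion}\label{surgery}
Suppose that the pair has Property~1. After surgery along $E$, mirrors can be chosen so that:
\begin{enumerate}
\item the new pair has Property~1;
\item the old and the new $\Sigma$ have a diagram in common;
\item the largest number of faces of a cell does not increase.
\end{enumerate}
\end{assertion}

\begin{proof}
Let $Q$ be the other piece adjacent to $S$. Each of $\Pi_P$, $\Pi_Q$ meets $c$ in two points. Slide $\Pi_Q$ along $c$, by an isotopy which is supported near $c$ and preserves $S$ and $\Sigma'$, until the two mirrors and their positive sides match near $c$. Take a thin product neighborhood $N$ of $E$ in $P$ in which $L$ and $\Pi_P$ are products. The new pieces are the closures of the two components of $P\setminus N$, and $Q\cup N$. Since $E\cap\Pi_P$ is one arc, $\Pi_P$ restricts to mirrors of the first two. The surface $\Pi_Q\cup(\Pi_P\cap N)$ is obtained from $\Pi_Q$ by adding a band that divides one boundary circle into two. It is a mirror of $Q\cup N$.

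(1) The only new face of $\Sigma'$ is the union of $E$ and the face across $c$, and this is bisected. Each new face of $\Sigma$ is an old face together with a parallel copy of $E$, and lies in a piece $P'$ of $\Sigma'$ with $E\subset\partial P'$. The mirror of $P'$ meets the sphere containing $E$ in one circle, and meets $c$ twice. Hence it meets $E$, and the parallel copy, in one arc. So these faces are bisected too.

(2) On each disk of $S\setminus c$, the two mirrors give arcs which agree near their ends, and so are isotopic relative to a neighborhood of $c$. We can therefore choose the path $\psi$ for $S$ to be constant near $c$, with $\psi_u(c)$ a great circle through the poles. Its braid diagram consists of two rectangular braids side by side. On each new sphere, use the same path on the part coming from $S$, and a constant path on the copy of $E$. The resulting diagram is the old one.

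(3) Four distinct cells meet along $c$. The two adjacent to $E$ each lose one half of $N$, and in each of them $E$ is merged with an adjacent face. The other two each gain one half of $N$, and in each of them two faces are enlarged by disks. No other cell gains a face.
\end{proof}

\begin{assertion}\label{cells}
If each cell has at most $\nu$ faces, where $\nu\ge2$, and each sphere of either system has at most $t$ punctures, then $\tau(\Sigma)\le\nu t$. Here we allow $\Sigma'=\emptyset$.
\end{assertion}

\begin{proof}
A piece $P$ of $\Sigma$ is simply connected, so the graph dual to its decomposition into cells is a tree. The cells having a face on a given component of $\partial P$ span a subtree. For each sphere $S$ of $\Sigma$, add a node and join it to one cell on each side that has a face on $S$. This gives a tree, and we place $S$ at its own node.

The load at $S$ is at most $2t$. If the route of an arc of $L\cap P$ contains a cell $W$, then $W\subset P$, and the arc either meets $W$ or ends on a sphere containing a face of $W$. In both cases it meets a sphere containing a face of $W$. There are at most $\nu t$ such arcs.
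\end{proof}

We call a system {\it layered} if its pieces have non-negative integer indices such that the two pieces adjacent to any sphere have consecutive indices. The $i$-th {\it layer} is the union of the spheres between indices $i-1$ and $i$. The system is {\it $t$-layered} if each layer has at most $t$ punctures. Placing the $i$-th layer at the $i$-th node of a path then gives $\lambda(\Sigma)\le2t$. Under surgery the new pieces inherit indices, so a layered system stays layered. If the disk is unpunctured, a $t$-layered system stays $t$-layered.

\subsection{From two diagrams to a pair of systems}

In this subsection we prove the following.

\begin{proposition}\label{exist}
Let $D$ and $D'$ be diagrams of $L$ with $\omega\le k$. There is a pair $(\Sigma,\Sigma')$ with Property~1 such that:
\begin{enumerate}
\item $D$ is $Ck$-equivalent to the diagrams of $\Sigma$, and $D'$ to those of $\Sigma'$;
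\item each cell has at most $28$ faces, and each sphere has at most $Ck$ punctures;
\item if $\omega=\lambda$, both systems are $Ck$-layered.
\end{enumerate}
\end{proposition}

\head{A Morse function obtained from a diagram}

Take a layout of $D$ in a tree $T$ with loads at most $k$. Give the edges of $T$ length one, and choose an end of $T$ as root. Map each edge of $D$ monotonically onto its route, and extend to a continuous map $S^2\to T$. After composing with distance from the root, we have a function which is monotone on each of at most two subarcs of every edge of $D$. Approximate it within $1/10$ by a Morse function $h$ without critical points on $D$, whose restriction to the strands of $D$ is Morse with at most $C$ critical points on each edge. We take all these critical values, and the values at the crossings, to be distinct.

A component of a level set of $h$ maps into the open star of one node. Hence it meets at most $k$ edges of $D$, in at most $Ck$ points. If $T$ is a path, the same holds for the whole level set.

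We extend $h$ to $S^3$ by spanning each level circle with a disk on each side of $S^2$. In detail, regular level circles cut $S^2$ into annuli without critical points, disks with one extremum, and pairs of pants with one saddle. These are the equatorial sections of, respectively, a product $S^2\times I$, a ball with a radial function, and the elementary cobordism joining two spheres into one. Glue these 3-manifolds in the same pattern. The pattern is a tree, so the result is $S^3$. It carries a Morse function $f$ extending $h$, and every regular level component of $f$ is a 2-sphere meeting the projection sphere in one circle. We recover $L$ by pushing the overpasses of $D$ off the projection sphere within the levels of $f$.

In the same way $D'$ gives a function $g$. We identify the two copies of $(S^3,L)$ by an orientation preserving diffeomorphism.

\head{The graphic}

Put $\Phi=(f,g):S^3\to\R^2$. The functions $f$ and $g$, together with their restrictions to $L$, are stable. So a small perturbation changes each of them only by a diffeomorphism of $(S^3,L)$ and a reparametrization of $\R$, and we may suppose that $\Phi$ is generic (see \cite{KLP,KS}). Thus each singular point of $\Phi$ lies off $L$, and in suitable local coordinates in source and target it is one of
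$$(x,\,y^2+z^2),\qquad (x,\,y^2-z^2),\qquad (x,\,y^3-xy+z^2).$$
These are the definite fold, the indefinite fold and the cusp. Also $\Phi|_L$ is an immersion.

The {\it graphic} is the image of the union of $L$ and the singular set. Its only multiple points are transverse double points, away from the cusps. Vertical and horizontal tangents occur only at the images of critical points of $f$, $f|_L$, $g$ and $g|_L$. These images, the double points and the cusps are the {\it special points}. We may suppose that they have distinct abscissae and distinct ordinates, and that a point with the abscissa of one and the ordinate of another is not on the graphic.

By a {\it fiber} we mean a connected component of the preimage of a point. A fiber contains at most two points which are singular or lie on $L$. A fiber is {\it exceptional} if it consists of two indefinite fold points joined by four edges. We then also call its image, and the coordinates of its image, exceptional.

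For a compact interval $J$, a {\it fibered mirror} over $J$ is a properly embedded surface $\Pi\subset f^{-1}(J)$, containing $L\cap f^{-1}(J)$ and dividing $f^{-1}(J)$ into two closed sides, such that:
\begin{enumerate}
\item[(a)] $\Pi$ is transverse to the fibers at regular points of $\Phi$, and near each singular point it is $\{z=0\}$ in coordinates as above;
\item[(b)] every fiber meets each side in a non-empty connected set.
\end{enumerate}

\begin{assertion}\label{fibered}
Suppose that the ends of $J$ are regular values of $f$ and $f|_L$, and that $J$ contains at most one critical value of $f$. Then a fibered mirror $\Pi$ restricts to a mirror of each component $P$ of $f^{-1}(J)$. If $r$ is a regular value of $g$ and $\partial J\times\{r\}$ misses the graphic, this mirror bisects each component of $g^{-1}(r)\cap P$.
\end{assertion}

\begin{proof}
Let $A$ be a compact connected union of fibers. Its intersection with either side maps onto the space of fibers of $A$, which is compact, Hausdorff and connected. By (b) the point preimages are connected. So this intersection is connected.

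By (a), $\Pi$ is transverse to the regular levels of $f$ and $g$. The preceding observation now shows that $\Pi$ meets each regular fiber in two points, meets each regular level sphere of $f$ in one circle, and bisects each component of $g^{-1}(r)\cap P$. It also shows that $\Pi$ divides $P$ into two connected parts. As $P$ is simply connected, $\Pi\cap P$ is connected. By (a), the restriction of $f$ to $\Pi\cap P$ is Morse with at most one critical point. Hence $\Pi\cap P$ is an annulus, a disk or a pair of pants.
\end{proof}

\begin{assertion}\label{local}
A fibered mirror exists over some neighborhood of any value $s$ which is not an exceptional abscissa. It also exists over any compact interval containing no abscissa of a special point.
\end{assertion}

\begin{proof}
Only finitely many fibers $Z\subset f^{-1}(s)$ are singular or meet $L$. We first construct $\Pi$ in a small neighborhood of each such $Z$ which is a union of fibers.

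\smallskip\noindent{\bf Case 1}\quad $Z$ is a definite fold point.

Take $\{z=0\}$.

\smallskip\noindent{\bf Case 2}\quad $Z$ is a regular circle.

Choose two points of $Z$, including all points of $Z\cap L$. Through each take a small disk transverse to $Z$. At a point of $L$ the disk is chosen to contain the nearby arc of $L$; this is possible because $\Phi|_L$ is an immersion.

\smallskip\noindent{\bf Case 3}\quad $Z$ is a circle with a cusp point.

Take $\{z=0\}$ at the cusp, and a transverse disk at one other point. Near the cusp a regular preimage is $z^2=v+xy-y^3$, with $x$ and $v$ fixed. It consists of an arc meeting $\{z=0\}$ once, and possibly an oval meeting it twice.

\smallskip\noindent{\bf Case 4}\quad $Z$ contains an indefinite fold point.

Then $Z$ is a connected 4-valent graph with one or two vertices. As it is not exceptional, it is either a figure eight, or two loops whose vertices are joined by two edges. The fiber is oriented, and at a vertex opposite half-edges are both incoming or both outgoing. So a loop uses two adjacent half-edges, and we can choose the coordinates so that these are the ones with $y>0$. Take $\{z=0\}$ at each vertex. Take also a transverse disk at one point of each loop, including the point of $Z\cap L$, if there is one, as in Case~2.

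Consider a nearby regular preimage, near a vertex and its loop. If $y^2-z^2>0$ there, the loop becomes a circle meeting $\Pi$ twice, and the other two half-edges are joined by an arc meeting $\Pi$ once. If $y^2-z^2<0$, they are joined by an arc running around the loop, which again meets $\Pi$ once.

\smallskip
In all four cases, therefore, every nearby regular fiber meets $\Pi$ in exactly two points. On a singular fiber other than a point, each loop is divided into two halves lying on opposite sides, and two edges joining distinct vertices lie on opposite sides. So (b) holds.

If $J$ is a small neighborhood of $s$, the rest of $f^{-1}(J)$ is a union of trivial circle bundles over rectangles $J\times[r,r']$, disjoint from $L$. In each, $\Pi$ is given as two disjoint sections near $J\times\{r\}$ and near $J\times\{r'\}$. These extend to two disjoint sections over the rectangle, since the space of pairs of distinct points of a circle is connected. The resulting surface divides $f^{-1}(J)$ into two sides, because the components of $f^{-1}(J)$ are simply connected. This proves the first statement.

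Over an interval as in the second statement, the functions $g|_{f^{-1}(s)}$ are Morse, and their critical values and their values on $L$ are all distinct. Such a family is trivial: the levels of $f$ can be identified so as to preserve $L$ and the fibers. We transport the intersection of a fibered mirror with one level.
\end{proof}

We do not construct a fibered mirror across an exceptional fiber. The next observation allows us to put each such fiber on the boundary of the pieces of both systems at once.

\begin{assertion}\label{slopes}
At an exceptional point, the slopes of the two branches of the graphic have the same sign.
\end{assertion}

\begin{proof}
Let $Z$ be the exceptional fiber. Over each of the four adjacent sectors, the preimage near $Z$ is obtained by pairing incoming with outgoing edges at both vertices. This gives one or two circles, and the number changes when we cross either branch. So two opposite sectors have one circle. If the slopes had opposite signs, either the vertical or the horizontal line through the point would pass through these two sectors. A neighborhood of $Z$ in the corresponding level sphere would have Euler characteristic $\chi(Z)=-2$ and two boundary circles. It would have genus one, which is impossible.
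\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
Choose regular values $s_1<s_2<\dots<s_m$ of $f$ and $f|_L$, starting below and ending above the range of $f$, and including all exceptional abscissae. By Assertion~\ref{local} we can do this so that each interval $[s_i,s_{i+1}]$ contains at most one abscissa of a special point, and either has a fibered mirror or has an exceptional endpoint. Choose values $r_j$ for $g$ in the same way. This grid may be taken as fine as we wish, and such that its only vertices on the graphic are the exceptional points.

We perturb the grid in two ways. By Assertion~\ref{slopes}, one of the two closed upper quadrants at each exceptional point meets the graphic locally only in that point. In grid A, each exceptional ordinate is increased slightly. In grid B, each exceptional abscissa is instead moved slightly toward that quadrant. During the linear interpolation from A to B, no vertex of the grid meets the graphic and no line passes a critical value. So the two pairs of unions of level spheres are ambient isotopic, by an isotopy preserving $L$. Let $(\Sigma,\Sigma')$ be the pair given by grid A.

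In grid A, an interval $[s_i,s_{i+1}]$ with an exceptional endpoint can be shortened slightly at that end, without changing the diffeomorphism type of its preimage together with $L$ and $\Sigma'$. It then has a fibered mirror. Hence by Assertion~\ref{fibered}, every piece of $\Sigma$ has a mirror bisecting the faces of $\Sigma'$. The same argument for $g$ in grid B gives mirrors for the pieces of $\Sigma'$ bisecting the faces of $\Sigma$. Thus the pair has Property~1.

A cell is a component of the preimage of a rectangle of the grid. If the grid is fine, compactness shows that each cell lies in one of finitely many small neighborhoods of fibers. In such a neighborhood the preimage of a point has at most three components. So the cell contains at most $12$ circles of $\Sigma\cap\Sigma'$, each lying in two of its faces. A face without boundary contains two definite fold points. The neighborhood contains at most one arc of definite fold points, whose image meets each side of the rectangle at most twice. Hence there are at most four such faces, and at most $28$ faces in all. The other statements in (2) and (3) follow from the construction of $f$ and $g$. In particular $\omega(\Sigma)\le Ck$, by Assertion~\ref{cells} or by the layering.

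It remains to prove (1). We may suppose that the overpasses of $D$ miss $\Sigma$, and miss the pieces containing critical points of $f$ or $f|_L$. In those pieces the projection sphere of $D$ gives a mirror. Every other piece is a product in which $L$ is a braid. Regard it as a collar containing all its crossings, followed by a thin product piece with the projection sphere as mirror. With these mirrors, $D$ is a diagram of $\Sigma$. Each piece has at most three boundary spheres, and so contains at most $Ck$ arcs. Applying Proposition~\ref{change} to one piece at a time, we change these mirrors to those chosen above. The same argument applies to $D'$.
\end{proof}

\subsection{Untwisting parallel circles}

For path-width we also need to bound the number of circles in which two layers meet. The following is a version, for planar surfaces, of the simultaneous drawing of two planar graphs with few bends \cite{EK}.

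\begin{assertion}\label{drawing}
Let $Y$ be a compact planar surface. Let $\mathcal A$ and $\mathcal B$ each be a finite family of disjoint properly embedded arcs, with all endpoints distinct. There is a diffeomorphism $\varphi$ of $Y$, equal to the identity near $\partial Y$, such that any $\alpha\in\mathcal A$ meets any $\varphi(\beta)$, $\beta\in\mathcal B$, transversely in at most $100$ points.
\end{assertion}

\begin{proof}
We may suppose that $Y$ is connected. Collapse each boundary circle to a vertex, so that $\mathcal A$ becomes a graph on a sphere. Add edges to make it connected, and take a spanning tree. The boundary of a thin neighborhood of the tree, pushed so as to pass once through each vertex, is a simple closed curve crossing the interior of each edge at most twice. Cutting this curve at a point orders the vertices and the crossing points. The curve divides each edge into at most three arcs, each on one side of it.

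Place the vertices and crossing points anywhere in the plane with abscissae in this order. Draw each arc from the first side with three segments: almost vertically upward, horizontally at a great height, and almost vertically downward. Nested arcs get nested heights, and arcs with a common end fan out in their given order. Draw the arcs from the second side downward in the same way. This drawing is the image of the given graph under a homeomorphism of the sphere, which we can take to preserve orientation. Each edge has at most nine segments.

The family $\mathcal B$ gives a second order on the vertices. Put each vertex at the point whose coordinates are its ranks in the two orders. Draw $\mathcal A$ as above, and draw $\mathcal B$ with the roles of the axes exchanged. In general position, two edges cross at most $81$ times.

Round the corners and remove small disks about the vertices. We obtain two orientation preserving identifications of $Y$ with the same surface. Their difference is a diffeomorphism preserving each boundary circle. Make it the identity near $\partial Y$ by linear interpolation in thin collars, using a lift to $\R$ that moves each point through less than two turns. This adds at most two crossings for each of the four pairs of ends of $\alpha$ and $\beta$.
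\end{proof}

\begin{proposition}\label{untwist}
Let $\Sigma$ and $\Sigma'$ be $t$-layered systems with Property~1, with layers $F_i$ and $G_j$. Suppose that no circle of $\Sigma\cap\Sigma'$ bounds an unpunctured disk in either system. Then there is an orientation preserving diffeomorphism $\varphi$ of $S^3$, fixing $L$, such that $(\Sigma,\varphi(\Sigma'))$ has Property~1 and each $F_i\cap\varphi(G_j)$ has at most $400t^2$ components.
\end{proposition}

\begin{proof}
Let $X_0$ be the union of $\Sigma\cap\Sigma'$ and all unpunctured annular faces. A thin regular neighborhood $X$ of $X_0$ misses $L$. It is a circle bundle over a compact surface $Y$, and both systems meet it in unions of circles of the bundle. Every closed surface in $S^3$ separates, so every simple closed curve in $Y$ separates its component. Hence $Y$ is planar and $X=Y\times S^1$. Since the systems consist of spheres, they meet $X$ in the preimages of two families of arcs $\mathcal A$ and $\mathcal B$.

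The components of $X\cap S$, for a sphere $S$ of either system, correspond to the parallelism classes of intersection circles in $S\setminus L$. These circles are disjoint and have punctures on both sides. A sphere with $p$ punctures carries at most $2p$ such classes. So each layer contributes at most $2t$ arcs. Take the diffeomorphism of Assertion~\ref{drawing} times the identity of $S^1$, and extend it by the identity outside $X$. This gives $\varphi$, with the stated bound.

To obtain Property~1, we adjust the mirrors before fixing $X$. The mirror of a piece $P$ meets each annular face in $P$ in two spanning arcs. For a face of the other system this is Property~1. For a face in $\partial P$, it holds because the mirror meets the sphere in one circle and meets each end of the annulus twice. By isotopies preserving all faces and $L$, make these arcs transverse to the circles of the bundle. If $X$ is thin enough, each circle of the bundle in $P$ now meets $\Pi_P$ transversely in two points. Therefore $\Pi_P$ bisects every annulus in $X\cap P$ which is the preimage of an arc.

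A face of $\varphi(\Sigma')$ in a piece of $\Sigma$ is a union, along boundary circles, of such annuli and of old faces with boundary collars removed. Hence it is bisected. The same argument applies to the faces of $\varphi^{-1}(\Sigma)$ in the pieces of $\Sigma'$, and gives the other half of Property~1.
\end{proof}

\section{Main result}

We first prove the result for diagrams.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following properties. Let $D$ and $D'$ be diagrams of the same non-splittable link, and let $k\ge1$.
\begin{enumerate}
\item If both have tree-width at most $k$, they are joined by Reidemeister moves through diagrams of tree-width at most $Ck$.
\item If both have path-width at most $k$, they are joined by Reidemeister moves through diagrams of path-width at most $Ck^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use $\omega=\tau$ for (1) and $\omega=\lambda$ for (2). Take the pair $(\Sigma,\Sigma')$ of Proposition~\ref{exist}, and let $t=Ck$ be the bound given there for the punctures on a sphere, or on a layer. We keep the same names for the systems as they change.

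We will make the systems disjoint, keeping Property~1, by steps after each of which the old and the new system have a diagram in common. Suppose that both systems have $\omega\le M$ throughout. Suppose also that at the end $\omega(\Sigma\cup\Sigma')\le M$, and that each piece of $\Sigma\cup\Sigma'$ contains at most $M$ arcs of $L$. We claim that $D$ and $D'$ are then $C(M+k)$-equivalent. By Proposition~\ref{diagrams}, they are $C(M+k)$-equivalent to diagrams of the final $\Sigma$ and the final $\Sigma'$, respectively. By Property~1 and Remark~\ref{moves}(2), these are diagrams of $\Sigma\cup\Sigma'$ for two choices of mirrors. Proposition~\ref{change}, applied to one piece at a time, proves the claim.

\medskip\noindent{\bf Case 1}\quad $\omega=\tau$.

If the systems intersect, then there are disk faces. Among the disk faces of both systems, choose one, $E$, with the fewest punctures. The circle $\partial E$ divides a sphere $S$ of the other system into two disks. Each of them contains a disk face, so each has at least as many punctures as $E$. Consequently neither of the two spheres obtained by surgery along $E$ has more punctures than $S$.

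Repeat this until the systems are disjoint. Every sphere always has at most $t$ punctures, and by Assertion~\ref{surgery} every cell always has at most $28$ faces. Assertion~\ref{cells}, applied at each stage and finally to $(\Sigma\cup\Sigma',\emptyset)$, shows that we may take $M=28t$. This proves (1).

\medskip\noindent{\bf Case 2}\quad $\omega=\lambda$.

First perform surgeries along unpunctured disk faces of either system, as long as any exist. Both systems remain $t$-layered. Proposition~\ref{untwist} now applies, and we replace $\Sigma'$ by $\varphi(\Sigma')$, which has the same diagrams. Let $F_1,\dots,F_m$ be the layers of $\Sigma$, and $G_1,\dots,G_n$ those of $\Sigma'$. Each $F_i\cap G_j$ has at most $q=400t^2$ components.

From now on $\Sigma$ is fixed. Perform surgeries on $\Sigma'$ along disk faces in $F_1$ until $\Sigma'$ misses $F_1$. Then do the same for $F_2$, and so on. Consider a moment when $F_1,\dots,F_i$ have been dealt with and no surgery beyond $F_{i+1}$ has been made, where $0\le i\le m$. For $p<i$, let $R_p$ be the union of the pieces of $\Sigma$ with index $p$. Let $R_i$ be the union of those with index at least $i$. Each sphere of $\Sigma'$ lies in one $R_p$.

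A surgery of $G_j$ along a disk in a layer of $\Sigma$ adds at most $t$ punctures on each side of that layer, and close to it. There are at most $q$ such surgeries for each layer. Only those along $F_p$ and $F_{p+1}$ add punctures in $R_p$. Hence
$$|G_j\cap R_p\cap L|\le t+3qt$$
for all $j$ and $p$. Lay out the spheres of $\Sigma'\cup F_1\cup\dots\cup F_i$ on a path, with one node for each entry of the list
$$G_1\cap R_0,\dots,G_n\cap R_0,\ F_1,\ G_1\cap R_1,\dots,G_n\cap R_1,\ F_2,\ \dots,\ F_i,\ G_1\cap R_i,\dots,G_n\cap R_i.$$
The route of an edge in $R_p$ stays within the block of nodes for $R_p$ and the adjacent nodes $F_p$, $F_{p+1}$. If both ends of the edge are on $\Sigma'$, they are at equal or consecutive nodes. So every load is at most $2t+2(t+3qt)\le Ct^3$.

Deleting spheres does not increase $\lambda$, so $\lambda(\Sigma')\le Ct^3$ throughout. At the end the same layout gives $\lambda(\Sigma\cup\Sigma')\le Ct^3$. The boundary of a piece of $\Sigma\cup\Sigma'$ lies in $F_p\cup F_{p+1}\cup((G_j\cup G_{j+1})\cap R_p)$ for some $p$ and $j$, so the piece contains at most $Ct^3$ arcs. We may therefore take $M=Ct^3$. This proves (2).
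\end{proof}

We now return to positions. We work in $\R^3$ with the height function $z$. This includes positions in $S^2\times\R$, since we may delete a vertical line that misses the links.

\begin{theorem}\label{trunk}
There is a universal constant $C$ with the following property. Let $L_0$ and $L_1$ be Morse positions of the same non-splittable link, each meeting every level in at most $t$ points. Then there is an isotopy $L_u$ $(0\le u\le1)$ from $L_0$ to $L_1$ such that every $L_u$ meets every level in at most $Ct^3$ points.
\end{theorem}

\begin{proof}
We may work with polygonal links, and bound the number of edges meeting each level. Rounding the corners and perturbing slightly then gives a generic smooth isotopy, and changes the bound by a constant factor. By a {\it lift} of a diagram in the horizontal plane we mean a link which has that diagram when viewed from above. We need two observations.

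First, two lifts of the same diagram, without horizontal edges and with trunks $t_0$ and $t_1$, are joined through lifts with trunk at most $t_0+t_1$. Indeed, let $z_0$ and $z_1$ be their height functions on the common immersed curves, and consider
$$\min(z_0+v,\ z_1),\qquad v\in\R.$$
At each crossing the overpass is higher for both functions, and hence for their minimum. So this is a family of lifts. It is a translate of the first lift for very negative $v$, and equals the second for large $v$. Each of its level sets lies in the union of a level set of $z_0$ and a level set of $z_1$.

Second, a diagram with $\lambda\le M$ has a lift with trunk at most $CM$. To see this, give the crossings distinct heights in the order of a layout, raise each overpass slightly, and make each edge monotone (with one extremum if it is a loop). Moreover any given Reidemeister move can be carried out on such a lift. Over the small disk in which the move occurs, bring the at most three strands to separate ranges of height, and move them there. This involves a bounded number of additional edges. The same is true when an arc passes across the point at infinity of the plane: raise a small part of it above the rest of the link and swing it across. An isotopy of the plane lifts without changing heights.

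Now perturb $L_i$ $(i=0,1)$ so that its projection to the $(x,z)$-plane is generic, and apply the map $(x,y,z)\mapsto(x,z+\varepsilon y,z)$ for small $\varepsilon>0$. This map is isotopic to the identity through level preserving maps. The image of $L_i$ is a lift of a diagram $D_i$ whose underlying graph is that of the $(x,z)$-projection. Ordering the crossings by height gives $\lambda(D_i)\le Ct$. By Theorem~\ref{main}(2), $D_0$ and $D_1$ are joined by Reidemeister moves through diagrams with $\lambda\le Ct^3$. Lift each move by the second observation, and join consecutive lifts, including the images of $L_0$ and $L_1$, by the first.
\end{proof}

\begin{remark}
A position with trunk $t$ has width at least $2+4+\dots+t+\dots+4+2=t^2/2$. Hence a position of width $w$ can be moved to any prescribed thin position of the same link with trunk at most $Cw^{3/2}$ throughout.
\end{remark}

\section{Example}

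In this section we show that the bound in Theorem~\ref{trunk} cannot be replaced by anything smaller than $2t$. The idea of turning a position upside down was used for bridge spheres by Johnson and Tomova \cite{JT}. For the trunk of a link, linking numbers are enough.

Take a vertical chain of five unknots $K_0,\dots,K_4$, in which consecutive components form Hopf links. We arrange that $K_i$ has one minimum, at height $i$, and one maximum, at height $i+3/2$. Fix $n\ge2$. For $1\le i\le4$, replace $K_i$ by a set $B_i$ of $n$ parallel copies with a full twist, each having one maximum and one minimum. The resulting link $L_0$ is non-splittable and has trunk $t=4n$. Let $L_1$ be its image under a rotation through $\pi$ about a horizontal axis.

\begin{claim}\label{bundles}
Every isotopy from $L_0$ to $L_1$ takes each $B_i$ to its rotated image.
\end{claim}

\begin{proof}
Consider the graph whose vertices are the components, two being adjacent if their linking number is non-zero. The component $K_0$ is the only vertex of degree $n$, and $B_i$ is the set of vertices at distance $i$ from it.
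\end{proof}

\begin{claim}
During every isotopy from $L_0$ to $L_1$, some level meets the link in at least $8n=2t$ points.
\end{claim}

\begin{proof}
At each moment, every component occupies a closed interval of heights. If two components have non-zero linking number, the interiors of their intervals meet. Otherwise a small vertical translation of one of them would separate them by a level.

Any two components of $B_1\cup B_2$ are linked. So the intersection $J$ of their intervals has non-empty interior, and its endpoints vary continuously. The same holds for the intersection $J'$ of the intervals of $B_3\cup B_4$. At the start $J$ is below $J'$, and by Claim~\ref{bundles} it is above $J'$ at the end. At some moment their midpoints agree. The level at that height meets each of the $4n$ components of $B_1\cup\dots\cup B_4$ at least twice.
\end{proof}

\end{document}
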